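# Real singularities with no totally real morsification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every real isolated singularity of a function of two variables has a Morse perturbation all of whose critical points are real. We show that this fails in three or more variables. In four variables an explicit example is $x_1^4+x_2^4-x_3^4-x_4^4-4x_1x_2x_3x_4+x_1^5$. We also construct, in a fixed dimension, real singularities whose Milnor numbers tend to infinity while the number of real critical points of their morsifications stays bounded.

## 1. Introduction

Let $f:(\mathbb C^n,0)\to(\mathbb C,0)$ be a *real singularity*: a holomorphic germ with real Taylor coefficients and an isolated critical point. Let $\mu(f)$ be its Milnor number.

A *morsification* of $f$ is a sequence of real holomorphic functions $G_j$, with only nondegenerate critical points, converging to $f$ uniformly near $0$. This covers morsifications taken from analytic families or from a versal deformation. For large $j$, the function $G_j$ has exactly $\mu(f)$ critical points near $0$. Let $r(f)$ be the largest $r$ such that, for some morsification, at least $r$ of these points are real for all large $j$. We say that $f$ has a *totally real morsification* if $r(f)=\mu(f)$.

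### Known results

For $n=1$, Chebyshev polynomials give $r=\mu$. For $n=2$, the equality was proved in three stages:

- by A'Campo [A] and Gusein-Zade [G], when all branches of $\{f=0\}$ are real;
- by Leviant and Shustin [LS], for a large class of germs with non-real branches;
- by Portilla Cuadrado [P] in 2026, in general.

For arbitrary $n$, Vassiliev [V, §6, Problem C] asked whether every component of the complement of the discriminant of a real versal deformation contains a function with $\mu(f)$ real critical points. He noted that this holds for simple singularities. To my knowledge, no singularity with $r(f)<\mu(f)$ was known in any dimension. (The singularity without an M-smoothing in [KOS] concerns a different question, the number of ovals of a smoothed curve.)

### New results

**Theorem A.** *For some even $d$ there is a nonempty open set of real ternary forms $f$ of degree $d$, each with an isolated critical point, such that $r(f)\le\mu(f)-2$. For every $n\ge3$ there is a real singularity in $n$ variables with no totally real morsification.*

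Together with [P], this shows that totally real morsifications always exist if and only if $n\le 2$. It also answers Vassiliev's question negatively: for these singularities, no component contains such a function.

**Theorem B.** *For $k\ge5$, the polynomial*
$$f_k=x_1^4+x_2^4-x_3^4-x_4^4-4x_1x_2x_3x_4+x_1^k$$
*has $\mu(f_k)=16k+17$ and $r(f_k)\le14k+23$. Moreover, $r<\mu$ on a nonempty open set of real quartic forms in four variables.*

**Theorem C.** *There are real polynomial singularities $f_k$ in $54$ variables with $\mu(f_k)\to\infty$ and $\sup_k r(f_k)<\infty$.*

So even in a fixed dimension there need be no lower bound for $r$ that grows with $\mu$. I have not tried to optimize the number $54$ or the degree in Theorem A.

### The method

The idea comes from the work of Fomin and Shustin on expressive curves [FS, §§2, 3, 7]. They study when the critical points of a plane polynomial are real by counting, along the branches of a polar curve, how many critical points are absorbed at infinity. In their criterion, conjugate places at infinity have to be joined by a real trigonometric curve.

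We make this count at the infinity of a rescaled morsification. Suppose that the leading form of $f$ is singular along a non-real line. A branch of the polar curve follows this line, from the scale of the perturbation out to the scale of $f$. That branch carries critical points, necessarily non-real, unless the line continues to a curve of critical points of the rescaled limit. In two variables such a continuation is available: $(x^2+y^2)^2$ deforms to $(x^2+y^2-1)^2$. In more variables we show how to obstruct it.

## 2. The obstruction

Give $x_1,\dots,x_n$ positive integer weights $w_i$ with greatest common divisor $1$, and write $t\cdot x=(t^{w_i}x_i)_i$. Let $P_e$ be the space of real weighted homogeneous polynomials of weight $e$, and put $P_{<d}=\bigoplus_{e<d}P_e$.

Fix $d>2\max w_i$ and $h\in P_d$. Let $J(h)\subset P_{<d}$ be spanned by the constants and by the polynomials $x^\beta\partial_ih$ of weight less than $d$. Fix a graded complement $N$ of $J(h)$ in $P_{<d}$.

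A *non-real node* of $h$ is a critical point $p\in(\mathbb C^*)^n$ such that the Hessian of $h$ at $p$ has rank $n-1$ and the orbit $\mathbb C^*\cdot p$ contains no real point. Euler's formula gives $h(p)=0$. The orbit differs from its conjugate: if $\bar p=t\cdot p$, then $|t|=1$ and $\sqrt t\cdot p$ is real.

### The polar branch at a node

The kernel of the Hessian at $p$ is tangent to the orbit. Hence $p$ is a nondegenerate critical point of the restriction of $h$ to the hyperplane $x_1=p_1$. Choose a small closed ball $B$ around $p$ in this hyperplane, and $\varepsilon>0$, with the following properties.

- The map $(t,u)\mapsto t\cdot u$ embeds $\mathbb C^*\times B$ in $\mathbb C^n$. Its image, the *tube* of $p$, is disjoint from its complex conjugate.
- Every holomorphic function within $\varepsilon$ of $h$ in the supremum norm on $B$ has exactly one critical point in the concentric ball of half the radius, and that point is nondegenerate.

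For a holomorphic function $G$, put $G^t(u)=t^{-d}G(t\cdot u)$ for $u\in B$. Whenever $\|G^t-h\|_B<\varepsilon$, let $u_G(t)$ be this critical point of $G^t$, and set
$$\psi_G(t)=G\big(t\cdot u_G(t)\big).$$
The curve $t\mapsto t\cdot u_G(t)$ is a branch of the polar curve $\partial_2G=\dots=\partial_nG=0$, and $\psi_G$ is holomorphic. Each zero of $\psi_G'$ gives a critical point of $G$ in the tube. The zero is simple if that critical point is nondegenerate.

For $g\in h+P_{<d}$, the function $\psi_g$ is defined for large $|t|$, and it is a Laurent series $\sum_{k\le d-1}c_kt^k$. We say that $g$ *breaks* $p$ if $\psi_g$ is not constant. Note that $\psi_h=0$.

If $K\in P_{<d}$ has top weight component $K_e$, then
$$\psi_{g+K}(t)-\psi_g(t)=K_e(p)\,t^e+O(t^{e-1})\qquad(t\to\infty).\tag{1}$$
Indeed, $\partial_s\psi_{g+sK}(t)=K(t\cdot u_{g+sK}(t))$, and $u_{g+sK}(t)=p+O(1/t)$ uniformly for $s\in[0,1]$.

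**Proposition 1.** *Let $\mathcal P$ be a finite set of non-real nodes of $h$. Suppose that for every nonzero $\nu\in N$ at least one of the following holds:*

(a) *$h+\nu$ breaks some $p\in\mathcal P$;*

(b) *$h+\nu$ has a non-real isolated critical point.*

*Consider real singularities $f=h'+(\text{terms of weight}>d)$ with $h'\in P_d$.*

1. *There is a neighbourhood $U$ of $h$ in $P_d$ such that $r(f)\le\mu(f)-2$ whenever $h'\in U$.*
2. *If* (a) *holds for all nonzero $\nu\in N$, and $h'=h$, then $r(f)\le\mu(f)-2(m-d+1)$. Here $m$ is the minimum, over $p\in\mathcal P$, of the order of $\psi_f$ at $t=0$.*

*Proof.* **Step 1: choice of $U$.** For $\nu\in N$ put $|\nu|=\max_k\|\nu_{d-k}\|^{1/k}$. The set $S=\{|\nu|=1\}$ is compact.

If $\nu\in S$ satisfies (a), then $g=h+\nu$ has the following property, for some $p\in\mathcal P$ and some large $R$:

> (a′) $\sup_{|t|\ge R}\|g^t-h\|_B<\varepsilon/2$, and on the circle $|t|=R$ the function $\psi_g'$ has no zero and has winding number at most $d-2$.

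If $\nu$ satisfies (b), then $g$ has this property:

> (b′) some closed ball disjoint from $\mathbb R^n$ contains a critical point of $g$ and has none on its boundary.

Both properties persist under small changes of the coefficients of $g$ in weights at most $d$. By compactness of $S$, there is $U$ such that $h'+\nu$ satisfies (a′) or (b′) for all $h'\in U$ and $\nu\in S$. Shrink $U$ so that also $J(h')+N=P_{<d}$ for $h'\in U$.

**Step 2: normalization.** Let $G_j\to f$ be a morsification. Consider the real automorphisms $\varphi_a:x_i\mapsto x_i+a_i(x)$ with $a_i\in P_{<w_i}$. For a real function $G$ near $f$, consider the map
$$(a,c)\longmapsto\big[(G\circ\varphi_a+c)_{<d}\big]\in P_{<d}/N,\qquad c\in\mathbb R,$$
where the subscript denotes the part of the Taylor series of weight less than $d$.

For $G=f$ this map vanishes at $(0,0)$. Its differential there is block triangular with respect to weight. The diagonal blocks are onto, because $J(h')+N=P_{<d}$. By the implicit function theorem, the map for $G_j$ has a zero $(a_j,c_j)\to0$. Replacing $G_j$ by $G_j\circ\varphi_{a_j}+c_j$, we may assume that $\nu_j=(G_j)_{<d}$ lies in $N$.

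We have $\nu_j\ne0$. Otherwise $G_j$ would vanish to order at least $3$ at the origin, since $d>2\max w_i$. Put $s_j=|\nu_j|$, so that $s_j\to0$. By Cauchy's estimates, along a subsequence
$$\widetilde G_j(x):=s_j^{-d}G_j(s_j\cdot x)\longrightarrow g=h'+\nu,\qquad\nu\in S,$$
locally uniformly on $\mathbb C^n$.

**Step 3: counting.** If $g$ satisfies (b′), then for large $j$ the function $\widetilde G_j$ has a non-real critical point. So $G_j$ has a conjugate pair of non-real critical points near $0$.

Suppose that $g$ satisfies (a′) at $p$. The function $\psi_f$ is holomorphic near $t=0$ and vanishes there to some order $m_p\ge d$. This order is finite, because the critical point of $f$ is isolated.

Fix a small $\rho>0$ such that $\psi_f'$ has no zero in $0<|t|\le\rho$. We also require that, for $|t|\le\rho$ and all large $j$, the terms of weight greater than $d$ contribute less than $\varepsilon/4$ to $G_j^t$ on $B$. By (a′), for large $j$ the function $\psi_{G_j}$ is then defined on the whole annulus $Rs_j\le|t|\le\rho$.

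On the outer circle $\psi_{G_j}'\to\psi_f'$, so the winding number of $\psi'_{G_j}$ there is $m_p-1$. On the inner circle the winding number is at most $d-2$, since $\psi_{G_j}(s_jt)=s_j^d\psi_{\widetilde G_j}(t)$ and $\widetilde G_j\to g$.

Hence $\psi_{G_j}'$ has at least $m_p-d+1\ge1$ zeros in the annulus, and they are simple. They give distinct critical points of $G_j$ in the tube, and complex conjugation gives as many more. None of these points is real. This proves both assertions. ∎

Call $\mathcal P$ *rigid* if, for $0<e<d$, every element of $P_e$ that vanishes on $\mathcal P$ lies in $J(h)$. For a rigid set, (a) holds for all nonzero $\nu\in N$: apply (1) with $g=h$ and $K=\nu$.

The formula for $\mu$ in the next lemma is a case of the Lê–Iomdin formula [I].

**Lemma 2.** *Let $f_0=h+(\text{terms of weight}>d)$ be a real germ whose restriction to $x_1=0$ has an isolated critical point. Suppose that the critical locus of $f_0$ consists of the closures of $b$ orbits of non-real nodes of $h$, and that these orbits contain a rigid set $\mathcal P$. Then there is a constant $C_0$ such that, for large $k$, the germ $f_k=f_0+x_1^k$ has an isolated critical point and*
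$$\mu(f_k)=bw_1(k-1)+C_0,\qquad\mu(f_k)-r(f_k)\ge2(kw_1-d+1).$$

*Proof.* The scheme $\Gamma=\{\partial_2f_0=\dots=\partial_nf_0=0\}$ meets $x_1=0$ only at the origin, so it is a complete intersection curve. The Milnor number of $f_k$ is the sum, over the branches of $\Gamma$ counted with multiplicity, of the orders of $\partial_1f_0+kx_1^{k-1}$.

Each of the $b$ orbits is a branch of multiplicity one and contributes $w_1(k-1)$. On the other branches $\partial_1f_0$ has finite order, so their total contribution $C_0$ is independent of $k$ for large $k$.

For $p\in\mathcal P$ we have $u_{f_k}(t)=p$ and $\psi_{f_k}(t)=p_1^kt^{kw_1}$. Now apply Proposition 1(2). ∎

## 3. Proof of Theorem B

Take all weights equal to $1$, and let
$$h=x_1^4+x_2^4-x_3^4-x_4^4-4x_1x_2x_3x_4.$$
With $\zeta^4=-1$, the substitution $x=(y_1,y_2,\zeta y_3,\zeta^{-1}y_4)$ turns $h$ into the classical $16$-nodal Kummer quartic $\sum y_i^4-4y_1y_2y_3y_4$.

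At a critical point, $y_i^4=y_1y_2y_3y_4$ for all $i$. So the critical locus consists of the $16$ lines through the points of the group
$$H=\{y:\ y_i^4=1\text{ for all }i,\ \ y_1y_2y_3y_4=1\}.$$
The group $H$ preserves $h$. The Hessian at $(1,1,1,1)$ has $12$ on the diagonal and $-4$ elsewhere, so its rank is $3$. At every nonzero critical point $x_1^4=-x_3^4\ne0$, so no such point is real. Thus the points of $H$ are non-real nodes.

We claim that they form a rigid set. Monomials in $y$ restrict to characters of $H$. Two monomials give the same character exactly when the difference $v$ of their exponents is congruent to some $(a,a,a,a)$ modulo $4$. For distinct monomials of the same degree at most $3$, we have $\sum v_i=0$ and $0<\sum|v_i|\le6$. This forces $v=\pm(1,1,1,-3)$, up to order.

Distinct characters are linearly independent. So a form of degree at most $3$ that vanishes on $H$ is a combination of the binomials $y_i^3-\prod_{j\ne i}y_j$. Up to a factor, these are the partial derivatives of $h$. The claim follows.

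Apply Lemma 2 with $f_0=h$ and $b=16$. Here $\Gamma$ is a union of lines of total degree $27$. On the remaining lines, of total degree $11$, the function $\partial_1h$ has order $3$. So the proof of the lemma works for every $k\ge5$, with $C_0=33$. We obtain $\mu(f_k)=16k+17$ and $\mu(f_k)-r(f_k)\ge2(k-3)$.

The last assertion of Theorem B is Proposition 1(1), applied to nonsingular quartic forms near $h$. ∎

## 4. Proof of Theorem C

We construct $h$ for which a single non-real node is a rigid set.

### The polynomial

Let $n=54$. Put $i^+=i+1$ for $i\le53$, and $54^+=53$. Then $i$ and $i^+$ always have opposite parity. Consider the $56$ monomials
$$m_j=x_j^{25}\prod_{i^+=j}x_i^2\quad(1\le j\le54),\qquad m_X=\prod_{i\text{ odd}}x_i,\qquad m_Y=\prod_{i\text{ even}}x_i,$$
with exponent vectors $\alpha_j,\alpha_X,\alpha_Y$. Each variable $x_i$ occurs in exactly three of them: in $m_i$, in $m_{i^+}$, and in one of $m_X,m_Y$.

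By diagonal dominance, $\alpha_1,\dots,\alpha_{54}$ is a basis of $\mathbb Q^{54}$. The linear relations among all $56$ vectors are therefore spanned by
$$\sum_{j\text{ odd}}\alpha_j=25\alpha_X+2\alpha_Y,\qquad\sum_{j\text{ even}}\alpha_j=2\alpha_X+25\alpha_Y.\tag{2}$$
In particular, a nonzero relation involves at least $27$ vectors.

Define rational weights $\omega_i$ by giving $m_1,\dots,m_{54}$ weight $1$. By (2), $m_X$ and $m_Y$ also have weight $1$. Explicitly,
$$\omega_1=\tfrac1{25},\qquad\omega_j=\tfrac{1-2\omega_{j-1}}{25}\ \ (2\le j\le52),\qquad\omega_{53}=\tfrac{23-50\omega_{52}}{621},\qquad\omega_{54}=\tfrac{23+4\omega_{52}}{621}.$$
Thus $0<\omega_i\le1/25$ for all $i$. For $j\le52$, the reduced denominator of $\omega_j$ is exactly $25^j$. Let $d$ be the least common denominator of the $\omega_i$, and put $w_i=d\omega_i$.

We choose the coefficients by prescribing the values of the terms at a critical point, as in the Horn–Kapranov parametrization [K]. For $0\le\theta\le\pi/2$ put
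$$\xi=e^{\mathrm i\theta},\qquad\eta=25\xi+2\bar\xi=27\cos\theta+23\,\mathrm i\sin\theta,\qquad c=\frac{\xi^{27}}{\eta^{25}\bar\eta^2}.$$
The argument $27\theta-23\arg\eta$ of $c$ goes from $0$ to $2\pi$. So we can fix $\theta\in(0,\pi/2)$ for which $c$ is real and negative. Set
$$h=m_1+\dots+m_{52}+c\,(m_{53}+m_{54})-m_X-m_Y\in P_d.$$

### The node

The vectors $\alpha_1,\dots,\alpha_{52},\alpha_X,\alpha_Y$ are linearly independent. So there is $p\in(\mathbb C^*)^{54}$ such that $m_X(p)=\eta$, $m_Y(p)=\bar\eta$, and, for $j\le52$, $m_j(p)$ equals $\xi$ if $j$ is odd and $\bar\xi$ if $j$ is even.

Let $\lambda_j$ be the value at $p$ of the $j$-th term of $h$, including its coefficient. By (2) and the choice of $c$,
$$\lambda_j=\xi\ \ (j\text{ odd}),\qquad\lambda_j=\bar\xi\ \ (j\text{ even}),\qquad\lambda_X=-\eta,\qquad\lambda_Y=-\bar\eta,$$
for all $j\le 54$. At $p$, the three terms of $x_i\partial_ih$ take the values $25\xi,\ 2\bar\xi,\ -\eta$, or their conjugates. These sum to zero, so $p$ is a critical point. Any two of the three values are linearly independent over $\mathbb R$.

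The orbit of $p$ has no real point, because $m_1/m_2=\xi^2\notin\mathbb R$ along it.

In logarithmic coordinates $y$ at $p$, the Hessian is the form $\sum\lambda_j(\alpha_j\cdot y)^2$, summed over all $56$ terms. A vector $y$ lies in its kernel exactly when the numbers $b_j=\lambda_j(\alpha_j\cdot y)$ satisfy $\sum b_j\alpha_j=0$. In that case
$$\sum b_j^2/\lambda_j=\sum b_j(\alpha_j\cdot y)=0.$$
The map $y\mapsto b$ is injective. So if the kernel had dimension at least $2$, every relation $b$ would arise in this way. But the relation $b=(1,\dots,1,-27,-27)$ gives
$$\sum b_j^2/\lambda_j=54\cos\theta\,\big(1-27^2/|\eta|^2\big)\ne0.$$
Hence the Hessian has rank $n-1$, and $p$ is a non-real node.

### Rigidity

**Lemma 3.** *If two distinct monomials have the same $\omega$-weight, and this weight is less than $1$, then the difference $v$ of their exponents is a difference of two of the $56$ vectors $\alpha$.*

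*Proof.* First we show that $v$ is an integer combination of the $\alpha$'s. Subtracting $v_{53}\alpha_X+v_{54}\alpha_Y$ leaves a vector of integer weight, supported on the first $52$ coordinates. If its last nonzero coordinate is the $j$-th, then the denominators of the $\omega_i$ force that coordinate to be divisible by $25$. Subtract the corresponding multiple of $\alpha_j$ and continue.

Now write $v=\sum_{j\le54}k_j\alpha_j$ with $k_j\in\mathbb Q$. By the first paragraph and (2), the class of $k_j$ modulo $\mathbb Z$ depends only on the parity of $j$. So $k_j=z_j+\kappa$ for odd $j$ and $k_j=z_j+\kappa'$ for even $j$, where $z_j\in\mathbb Z$ and $|\kappa|,|\kappa'|\le1/2$. Then
$$v=\sum z_j\alpha_j+s\alpha_X+s'\alpha_Y,\qquad s=25\kappa+2\kappa',\quad s'=2\kappa+25\kappa'.$$
The numbers $s,s'$ are integers, since $v$ is an integer vector.

Put $K=\sum|k_j|$. Since $v_i=25k_i+2k_{i^+}$, we have
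$$2>\sum_i\omega_i|v_i|\ge\sum_j|k_j|\Big(25\omega_j-2\sum_{i^+=j}\omega_i\Big)=\sum_j|k_j|\Big(1-4\sum_{i^+=j}\omega_i\Big)\ge\tfrac{17}{25}K.$$
So $K<3$. As $K\ge27(|\kappa|+|\kappa'|)$, both $|\kappa|$ and $|\kappa'|$ are less than $1/9$. Hence $|z+\kappa|\ge|\kappa|+\frac79|z|$ for every integer $z$, and likewise for $\kappa'$. Therefore
$$3>K\ge|s|+|s'|+\tfrac79\sum|z_j|,$$
and so $|s|+|s'|+\sum|z_j|<4$. Finally, $s+s'+\sum z_j=0$, because $v$ has weight zero. Since $v\neq0$, one coefficient is $1$, one is $-1$, and the rest vanish. ∎

**Lemma 4.** *The set $\{p\}$ is rigid.*

*Proof.* Let $M$ be the set of exponents of the monomials of a given $\omega$-weight $e<1$. A single monomial does not vanish at $p$, so assume $|M|\ge2$.

Fix $\beta_0\in M$. By Lemma 3, every other element of $M$ has the form $\beta_0+\alpha_j-\alpha_k$. Take two such elements, with index pairs $(j,k)$ and $(j',k')$. Their difference is again a difference of two $\alpha$'s. No nonzero relation has six or fewer terms, so $j=j'$ or $k=k'$. It follows that all the pairs share their first index, or all share their second. Hence
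$$M=\{\gamma+\alpha_j:j\in I\}\qquad\text{or}\qquad M=\{\gamma-\alpha_j:j\in I\}$$
for some integer vector $\gamma$ and some index set $I$. If $|M|=2$, we may use the first form.

The second form is impossible when $|I|\ge3$. In that case $x^\gamma$ would have weight $e+1<2$ and would be divisible by three of the $56$ monomials. The greatest common divisor of any two of these has degree at most $4$. So the least common multiple of three has weight at least $3-12/25>2$, a contradiction.

In the first form, $\gamma$ has weight $e-1<0$, so $\gamma_i<0$ for some $i$. Then every $m_j$ with $j\in I$ contains $x_i$, and so $|I|\le3$.

If $|I|=2$, the two monomials of weight $e$ take $\mathbb R$-independent values at $p$. No nonzero real combination of them vanishes there.

If $|I|=3$, the real combinations vanishing at $p$ form a line, spanned by $x^\gamma x_i\partial_ih$. The three monomials containing $x_i$ have greatest common divisor exactly $x_i$. So $x^\gamma x_i$ has nonnegative exponents, and this line lies in $J(h)$. ∎

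### End of the proof

Let $\Sigma$ be the union of the closures of the orbits of $p$ and $\bar p$. It is the common zero set of finitely many real weighted homogeneous polynomials $F_i$. Put
$$f_0=h+\sum a_iF_i^{\,d+1},$$
with general real coefficients $a_i$. The added terms have weight greater than $d$, and $f_0$ is critical along $\Sigma$.

The linear system spanned by $h$ and the $F_i^{\,d+1}$ has base locus $\Sigma$, which meets $x_1=0$ only at the origin. By Bertini's theorem, $f_0$ has no critical point on its zero level outside $\Sigma$. Likewise $f_0|_{x_1=0}$ has none on its zero level outside the origin. Near the origin, the critical points of a holomorphic germ vanishing at $0$ lie on its zero level.

So Lemma 2 applies with $b=2$. For $f_k=f_0+x_1^k$ and large $k$, we get $\mu(f_k)=2w_1(k-1)+C_0\to\infty$, while
$$r(f_k)\le2w_1(k-1)+C_0-2(kw_1-d+1)\le C_0+2d.\qquad∎$$

## 5. Proof of Theorem A

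Now $n=3$ and all weights equal $1$. The form $h$ will be a product of conics without real points.

A *configuration* is a finite set $\mathcal C$ of positive definite real quadratic forms whose conics in $\mathbb{CP}^2$ are pairwise transverse, with no point on four of them. Its multiple points are double or triple, and none is real. We represent points of $\mathbb{CP}^2$ by vectors in $\mathbb C^3$.

For $e\in\{0,1\}$, let $D_e(\mathcal C)$ be the space of families $(\delta_q)_{q\in\mathcal C}$, with $\delta_q\in P_e$, satisfying the following condition. For each multiple point $p$ there is $v\in\mathbb C^3$ such that
$$\delta_q(p)=dq_p(v)\quad\text{for all }q\in\mathcal C\text{ with }q(p)=0.\tag{3}$$
Such a $v$ is unique modulo $p$, and at a double point it always exists. The space $D_1(\mathcal C)$ contains the *translations* $(\partial_aq)_q$, where $a\in\mathbb R^3$.

**Lemma 5.** *There is a configuration with at least six members such that $D_0=0$ and $D_1$ consists only of translations.*

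*Proof.* **Enlargements.** A non-real point lies on a unique real line. Let $p,p'$ be double points of a configuration whose real lines differ. Then no three of $p,\bar p,p',\bar p'$ are collinear. The pencil of conics through these four points contains the definite form $\ell\bar\ell+\ell'\bar\ell'$, where $\ell$ and $\ell'$ are equations of the lines $pp'$ and $p\bar p'$.

All but finitely many members of the pencil are transverse to the old conics and miss the other multiple points. Adding such a definite member $q$ is called an *enlargement*. An element $\delta$ of $D_e$ extends to the enlarged configuration exactly when
$$\text{there is }l\in P_e\text{ with }\ l(p)=dq_p(v),\quad l(p')=dq_{p'}(v'),\tag{4}$$
where $v,v'$ are given by (3). The extension is unique, because $l$ is determined by its values at $p$ and $p'$.

Start from six general definite forms $z_1,\dots,z_6$, which form a basis of $P_2$. Among the configurations obtained from them by one or more enlargements, choose $\mathcal C$ with $\dim D_0+\dim D_1$ minimal.

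Fix $\delta\in D_e(\mathcal C)$. It is determined by the $\delta_{z_i}$. By minimality, it extends along every further sequence of enlargements. Condition (4) is linear in $q$, so at every further stage it holds for *all* real members of the pencil. Let $\hat\delta:P_2\to P_e$ be the linear map with $\hat\delta(z_i)=\delta_{z_i}$. We must show that $\hat\delta=0$ if $e=0$, and that $\hat\delta=\partial_a$ for some $a$ if $e=1$.

**Chains.** Let $y_0$ be the last form added to $\mathcal C$. Its triple points lie on at most four other conics, so it meets some $z_i$ only in double points. We may therefore enlarge by $y_0+tz_i$, for any general $t$ for which this form is positive definite. The new conic meets every other $z_{i'}$ only in double points, so we can repeat the step in a different direction.

Every member $y$ of such a chain satisfies
$$\delta_y=A(y):=\delta_{y_0}+\hat\delta(y-y_0).$$
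Nonconsecutive members of a chain meet only in double points. The cone of positive definite forms is open and connected. So a chain can pass arbitrarily close to any four prescribed definite forms, at pairwise nonconsecutive steps. Passing to the limit in (4) gives the following statement.

> $(*)$ Let positive definite forms $y_1,y_2$ meet transversally at $p$, and let positive definite forms $y_3,y_4$ meet transversally at $p'$. Assume that the real lines through $p$ and $p'$ differ. Define $v$ by $d(y_i)_p(v)=A(y_i)(p)$ for $i=1,2$, and define $v'$ in the same way from $y_3,y_4$ at $p'$. Then (4) holds for every real quadratic form $q$ vanishing at $p$ and $p'$.

The limit is legitimate because the points, the pencil, the classes of $v$ and $v'$, and the form $l$ all depend continuously on the data.

**Conclusion.** Take a positive definite form $y$ and nonproportional real linear forms $L,L'$. Choose $p\in\{y=L=0\}$ and $p'\in\{y=L'=0\}$. Put $q=y_3=y$ and $y_2=y_4=y+\epsilon LL'$, with $\epsilon\ne0$ small.

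Apply $(*)$ once with $y_1=y$ and once with $y_1=y+L^2$. In both cases $d(y_1)_p=dq_p$. Subtracting the two results gives $l\in P_e$ with
$$l(p)=\hat\delta(L^2)(p),\qquad l(p')=0.$$

If $e=0$, then $\hat\delta(L^2)=0$ for all $L$, so $\hat\delta=0$.

If $e=1$, then $l\in\mathbb RL'$ and $\hat\delta(L^2)-l\in\mathbb RL$. Since $L'$ is arbitrary, $\hat\delta(L^2)\in\mathbb RL$. A homogeneous quadratic map that is everywhere proportional to its argument is that argument times a linear function. So $\hat\delta(L^2)=2L(a)L$ for some $a\in\mathbb R^3$. Squares span $P_2$, and hence $\hat\delta=\partial_a$. ∎

**Lemma 6.** *Let $q_1,\dots,q_m$ be a configuration without triple points, with $m\ge2$. Put $h=\prod q_i$ and $d=2m$. In general real coordinates, the double points form a set $\mathcal P$ of non-real nodes of $h$. If $g\in h+P_{<d}$ breaks none of them, then $g=\prod Q_i+\mathrm{const}$, with $Q_i\in q_i+P_{<2}$.*

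*Proof.* For any such product $\Pi=\prod Q_i$, we have $\psi_\Pi=0$ at every node. Indeed, the polar branch lies on the intersection of two of the quadrics $Q_i=0$.

Choose $\Pi$ so that $K=g-\Pi$ has the least possible degree $e$, and suppose that $e\ge1$. By (1), the form $K_e$ vanishes at all the nodes.

By Max Noether's $AF+BG$ theorem, $K_e=a_1h/q_1+q_1K'$ for some forms $a_1,K'$. The form $K'$ then vanishes at the nodes of $h/q_1$. By induction on the number of factors, $K_e=\sum a_ih/q_i$ with $\deg a_i=e-d+2\le1$. Taking real parts, we may assume that the $a_i$ are real. Replacing each $Q_i$ by $Q_i+a_i$ lowers the degree of $K$, a contradiction. ∎

The next lemma says that a small triangle near a broken triple point produces a critical point.

**Lemma 7.** *Let $\mathcal C=\{q_1,\dots,q_m\}$ be a configuration with $m\ge4$. Let $Q_i^{(j)}$ be real quadratic polynomials converging to $q_i+l_i+c_i$, where $l_i\in P_1$ and $c_i\in\mathbb R$. Assume that for each $j$ their quadratic parts have no triple point. Assume also that either $(l_i)\notin D_1(\mathcal C)$, or $(l_i)=0$ and $(c_i)\notin D_0(\mathcal C)$. Then $g_j=\prod_iQ_i^{(j)}$ has a non-real isolated critical point for infinitely many $j$.*

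*Proof.* Let $p$ be a triple point at which (3) fails. We may assume that it lies on $q_1,q_2,q_3$ and that $p_1=1$. At $p$ we have $dq_3=A\,dq_1+B\,dq_2$ with $AB\ne0$.

Regard $p$ as a point of the plane at infinity of $\mathbb C^3$. Near it, use the coordinates
$$t=1/x_1,\qquad u_1=t^2Q_1^{(j)},\qquad u_2=t^2Q_2^{(j)}.$$
They depend on $j$ and converge as $j\to\infty$. In these coordinates
$$g_j=t^{-2m}E_j\,u_1u_2\,\big(\tau_j(t)+A_ju_1+B_ju_2\big).$$
Here $E_j,A_j,B_j,\tau_j$ are holomorphic and converge on a fixed neighbourhood of the origin. The limits of $E_j,A_j,B_j$ take nonzero values $E,A,B$ at the origin.

Since the quadratic parts have no triple point, $\tau_j(0)\ne0$. The limit $\tau$ satisfies $\tau(0)=0$ and $\tau'(0)=(l_3-Al_1-Bl_2)(p)$. If all $l_i$ vanish, the coefficient of $t^2$ in $\tau$ is $c_3-Ac_1-Bc_2$. So by hypothesis $\tau$ has order $1$ or $2$.

Let $\sigma_j$ be the least modulus of a zero of $\tau_j$, so that $0<\sigma_j\to0$. Factoring out the one or two zeros of $\tau_j$ near $0$, we find that along a subsequence
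$$\tau_j(\sigma_js)/\tau_j(0)\to T(s),$$
where $T$ is a polynomial of degree $1$ or $2$ with $T(0)=1$. Substitute $t=\sigma_js$ and $u_i=\tau_j(0)v_i$. Then
$$\sigma_j^{2m}\tau_j(0)^{-3}g_j\longrightarrow E\,s^{-2m}v_1v_2\,\big(T(s)+Av_1+Bv_2\big)$$
locally uniformly on $\{s\ne0\}$. The critical points of the limit off its zero set are the solutions of
$$Av_1=Bv_2=-T(s)/3,\qquad3sT'(s)-2mT(s)=0,\qquad sT(s)\ne0.$$

The polynomial $3sT'-2mT$ has the same degree as $T$, since $2m>6$. It does not vanish at $0$. At a root of $T$ of multiplicity $a$, it vanishes to order exactly $a-1$. So it has a root with $sT(s)\ne0$.

This root gives an isolated critical point of the limit, and hence one of $g_j$ for large $j$ in the subsequence. Its direction tends to $p$, so it is not real. ∎

*Proof of Theorem A.* Take $\mathcal C=\{q_1,\dots,q_m\}$ from Lemma 5. Choose configurations $\{q_i^{(j)}\}$ without triple points that converge to $\mathcal C$, and put $h_j=\prod_iq_i^{(j)}$. We claim that some $h_j$ satisfies the hypothesis of Proposition 1, with $\mathcal P$ the set of its double points.

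Suppose not. Then for each $j$ there is a nonzero $\nu_j$ in the complement $N_j$ of $J(h_j)$ such that $g_j=h_j+\nu_j$ breaks no node and has no non-real isolated critical point. By Lemma 6,
$$g_j=\prod_i\big(q_i^{(j)}+l_i^{(j)}+c_i^{(j)}\big)+\mathrm{const}.$$

The polynomial $g_j$ is not of the form $h_j(x+a)+\mathrm{const}$ with $a\in\mathbb R^3$. If it were, then $\partial_ah_j\in J(h_j)\cap N_j=0$, so $\nu_j$ would be constant and hence zero.

Make a real translation so that $l_1^{(j)}=0$. By the previous paragraph, the lower order terms $l_i^{(j)},c_i^{(j)}$ are still not all zero. After a real homothety and multiplication by a constant, we may assume that
$$\max_i\big(\|l_i^{(j)}\|,\ |c_i^{(j)}|^{1/2}\big)=1.$$
Along a subsequence these terms converge to a nonzero family $(l_i,c_i)$ with $l_1=0$.

If $(l_i)\ne0$, then $(l_i)$ is not a translation, because $\partial_aq_1=0$ forces $a=0$. So $(l_i)\notin D_1(\mathcal C)$. If $(l_i)=0$, then $(c_i)\notin D_0(\mathcal C)=0$. In both cases Lemma 7 gives a contradiction, and the claim follows.

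By Proposition 1(1), every nonsingular real form $f$ of degree $2m$ close enough to this $h_j$ satisfies $r(f)\le\mu(f)-2$. These forms make up a nonempty open set.

Finally, adding the square of a new variable preserves $\mu$ and does not increase $r$. Indeed, let $G_j$ be a morsification of $f+x_{n+1}^2$. The equation $\partial_{n+1}G_j=0$ defines the graph of a real holomorphic function of $x_1,\dots,x_n$. The restrictions of the $G_j$ to these graphs form a morsification of $f$ with the same critical points. This gives examples for every $n\ge3$. ∎
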